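\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dH}{\dim_{\rm H}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Dimension drop for curved intersections of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_1,\dots,E_k\subset\R$ be self-similar sets satisfying the open set condition, and let $f_1,\dots,f_k$ be real analytic functions such that $1,f_1,\dots,f_k$ are linearly independent. We prove that the set of $t$ with $f_i(t)\in E_i$ for all $i$ has Hausdorff dimension at most $\max\{\sum_i\dH E_i-(k-1),0\}$. The sets need not be homogeneous, they may coincide, and no arithmetic condition is imposed on their contraction ratios. In particular, Furstenberg's intersection bound holds for any two such sets under any $C^2$ map with non-vanishing second derivative. We also show that for strongly separated sets with two incommensurable ratios, no prescribed constant value of the derivative of a $C^1$ map forces dimension drop.
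\end{abstract}

\maketitle

\section{Introduction}

A guiding principle in the study of Cantor sets is that codimensions add under intersection unless the sets share some structure. For $E,F\subset\R$ and a map $f$, it predicts that
\begin{equation}\label{eq:F}
\dH(f(E)\cap F)\le\max\{\dH E+\dH F-1,0\}.
\end{equation}
When $E=F$ and $0<\dH E<1$, this is a strong form of \emph{dimension drop}, the property that $f(E)\cap E$ has smaller dimension than $E$. Shared structure is usually excluded by an arithmetic hypothesis on the contraction ratios or on the derivative of $f$. In this paper we show that curvature alone excludes it, for any number of self-similar sets.

We begin by fixing terminology. An \emph{iterated function system} (IFS) is a finite family of at least two maps $\phi_i(x)=\lambda_ix+t_i$ with $0<|\lambda_i|<1$. Its \emph{self-similar set} is the non-empty compact set $E=\bigcup_i\phi_i(E)$. The IFS is \emph{homogeneous} if all $\lambda_i$ are equal. It satisfies the \emph{strong separation condition} (SSC) if the union is disjoint, and the \emph{open set condition} (OSC) if the $\phi_i$ map some non-empty bounded open set onto pairwise disjoint subsets of itself. For a word $u=u_1\dots u_n$ we write $\phi_u=\phi_{u_1}\circ\dots\circ\phi_{u_n}$ and $\lambda_u=\lambda_{u_1}\cdots\lambda_{u_n}$. See \cite{Fal} for background.

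Furstenberg \cite{Fur70} conjectured \eqref{eq:F} for affine $f$ when $E$ and $F$ are invariant under multiplication by multiplicatively independent integers. Shmerkin \cite{Shm} and Wu \cite{Wu19} proved this, and their methods cover homogeneous self-similar sets with incommensurable ratios. Shmerkin and Usuki \cite{SU} recently treated non-homogeneous sets, for affine $f$, under a Diophantine condition on the logarithms of the ratios.

None of these results applies when $E=F$. In that case, Shmerkin \cite[Corollary 6.4]{Shm} proved \eqref{eq:F} for missing-digit sets and affine maps of irrational slope. Jiang, Li, Li and Wu \cite{JLLW} proved dimension drop for a homogeneous set of ratio $\rho$ and dimension less than one satisfying the OSC. They allow any $C^1$-diffeomorphism $f$ such that $\log|f'|/\log\rho$ is irrational on $E\cap f^{-1}(E)$.

Our first result needs neither homogeneity nor an arithmetic hypothesis.

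\begin{thm}\label{thm:two}
Let $E,F\subset\R$ be self-similar sets satisfying the OSC, and let $f\in C^2(\R)$. Then
\[
\dH\{x\in E: f(x)\in F,\ f''(x)\ne0\}\le\max\{\dH E+\dH F-1,0\}.
\]
In particular, \eqref{eq:F} holds if $f''$ does not vanish on $E\cap f^{-1}(F)$, and it holds for every real analytic $f$ that is not affine.
\end{thm}

This is the planar case of our main theorem, which says that non-degenerate curves are transverse to all products of self-similar sets.

\begin{thm}\label{thm:main}
Let $k\ge2$, and let $E_1,\dots,E_k\subset\R$ be self-similar sets satisfying the OSC. Let $f_1,\dots,f_k$ be $C^k$ functions on an open interval, and put $W=\det(f_i^{(l)})_{i,l=1}^k$. Then
\[
\dH\{t: W(t)\neq0,\ f_i(t)\in E_i\text{ for all }i\}\le\max\Big\{\sum_{i=1}^k\dH E_i-(k-1),\,0\Big\}.
\]
If the $f_i$ are real analytic and $1,f_1,\dots,f_k$ are linearly independent, then the restriction $W(t)\ne0$ may be omitted.
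\end{thm}

For a single set we obtain the following.

\begin{cor}\label{cor:single}
Let $E\subset\R$ be a self-similar set satisfying the OSC, with $d=\dH E<1$.
\begin{enumerate}
\item[(i)] If $f$ is real analytic and not affine, then $\dH(f(E)\cap E)\le\max\{2d-1,0\}<d$.
\item[(ii)] The set $\{x: x,x^2,\dots,x^k\in E\}$ has Hausdorff dimension at most $\max\{1-k(1-d),0\}$. In particular, it has dimension zero if $k\ge1/(1-d)$.
\end{enumerate}
\end{cor}

For example, the numbers $x$ such that $x$, $x^2$ and $x^3$ all lie in the middle-third Cantor set form a set of dimension zero.

\begin{rem}\rm
(i) The bound in Theorem \ref{thm:two} is optimal. Let $f$ be a diffeomorphism with $f''\neq0$, and suppose $\dH E+\dH F>1$. Marstrand's slicing theorem \cite{Mar}, applied to $f(E)\times F$, gives equality in \eqref{eq:F} for the maps $\gamma f+c$ with $(\gamma,c)$ in a set of positive measure.

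(ii) Theorem \ref{thm:main} also holds for closed sets $E_i\subset[0,1]$ invariant under $x\mapsto b_ix \pmod 1$, with arbitrary integers $b_i\ge2$. Indeed, by \cite{Fur67} such a set lies in a digit-restricted set in base $b_i^n$ whose dimension exceeds $\dH E_i$ by as little as we please.

(iii) Our bounds concern Hausdorff dimension only, and the proof needs the tangent direction to vary. It does not settle the question raised in \cite{SU} of whether \eqref{eq:F} holds for affine $f$ whenever no two non-empty compositions from the two systems have the same ratio.
\end{rem}

One might hope to reach non-homogeneous sets through a condition on the values of $f'$, as in \cite{JLLW}. Our last result shows that the theorem of \cite{JLLW} has no such extension.

\begin{thm}\label{thm:C1}
Let $E$ be generated by an IFS satisfying the SSC, with $\log|\lambda_1|/\log|\lambda_2|\notin\Q$. For every $\gamma>0$ there is a $C^1$-diffeomorphism $f$ of $\R$ such that $f'=\gamma$ on $E$ and $\dH(f(E)\cap E)=\dH E$.
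\end{thm}

We turn to other related work. Feng, Huang and Rao \cite{FHR} proved dimension drop for $C^1$-intersections of two self-similar sets when one does not embed affinely in the other. Corso and Shmerkin \cite{CS} obtained the bound of Theorem \ref{thm:main} for affine $f_i$ and homogeneous sets with pairwise incommensurable ratios. The work closest to ours is that of Yu \cite{Yu}. He asked how missing-digit sets meet curved manifolds and obtained the expected bound for sufficiently large missing-digit sets by Fourier analysis. He also suggested that the methods of \cite{Shm,Wu19} might adapt to curved hypersurfaces. Theorem \ref{thm:main} answers his question for curves in every dimension, for products of self-similar sets of any size.

Let us outline the proof of Theorem \ref{thm:main}. We take a random point of the intersection and cut its expansion into blocks. The argument has three steps.
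\begin{enumerate}
\item Pigeonholing gives a block length at which a block is almost independent of the tangent direction of the curve. The same block can then be projected along $k$ transverse directions (Lemma \ref{lem:transverse}).
\item We split the law of the block into pieces on which all $k$ projections have small doubling, and show that this loses almost no entropy (Lemma \ref{lem:labels}). This is the main step.
\item A Cantor set can fill only a definite proportion of the entropy of a variable with small doubling. This gives the bound (Lemma \ref{lem:group}).
\end{enumerate}
The third step rests on Hochman's inverse theorem \cite{Hoc}. The use of conditionally independent copies and the fibrewise treatment of doubling come from the entropic sumset calculus of \cite{Tao,GGMT}. Exploiting the stabilization of entropy across scales goes back to \cite{Fur70,Hoc}; see also Austin's proof \cite{Aus} of Furstenberg's conjecture. Comparing nearby projections of one measure is an idea I learned from Wu \cite{Wu25}.

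Section \ref{S2} contains the lemmas on sums. In Section \ref{S3} we bound the entropy of slices in a spread-out family of directions. Section \ref{S4} deduces Theorems \ref{thm:two} and \ref{thm:main} and Corollary \ref{cor:single}. Theorem \ref{thm:C1} is proved in Section \ref{S5}.

\section{Entropy of sums: Preliminary lemmas}\label{S2}

The goal of this section is Lemma \ref{lem:group}. In Sections \ref{S2}--\ref{S4} we fix $E_1,\dots,E_k$ as in Theorem \ref{thm:main}, numbered so that the dimensions $d_i=\dH E_i$ are non-decreasing. We put
\[
X=E_1\times\dots\times E_k,\qquad w_i=1-d_i,\qquad \sigma=\max\Big\{1-\sum_iw_i,\,0\Big\}.
\]
Thus $\sigma$ is the bound in Theorem \ref{thm:main}.

Logarithms are to base $2$, and integer parts of vectors are taken coordinatewise. We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. These are applied only to random variables with finitely many values.

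We use three standard inequalities. For independent $U,V_1,\dots,V_r$ in an abelian group, the Kaimanovich--Vershik inequality (see \cite{KV,GGMT}) states that
\begin{equation}\label{eq:KV}
H(U+V_1+\dots+V_r)-H(U)\le\sum_i\big(H(U+V_i)-H(U)\big).
\end{equation}
If $V_1,\dots,V_r$ are conditionally independent given $(U,G)$, then
\begin{equation}\label{eq:sub}
I(U;V_1,\dots,V_r\mid G)\le\sum_iI(U;V_i\mid G).
\end{equation}
Finally, let $A$ be an event determined by $(U,V)$, and suppose it has probability at most $q$ under the product of the laws of $U$ and $V$. Data processing for relative entropy gives
\begin{equation}\label{eq:event}
\PP(A)\log(1/q)\le I(U;V)+1.
\end{equation}

For an integer $m$ and a random variable $U$ with values in $\{0,\dots,2^m-1\}$, write $U^{[i]}=\lfloor2^{i-m}U\rfloor$. The following is Hochman's inverse theorem, applied to the laws of $2^{-m}U$ and $2^{-m}U'$.

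\begin{thm}[{\cite[Theorem 2.7]{Hoc}}]\label{thm:Hoc}
For $\e>0$ and $L\in\N$ there is $\delta>0$ such that the following holds for all large $m$. Let $U,U'$ be independent, with values in $\{0,\dots,2^m-1\}$, and suppose $H(U+U')<H(U)+\delta m$. Then there are disjoint sets $\mathcal I,\mathcal J\subset\{1,\dots,m\}$ with $\#(\mathcal I\cup\mathcal J)>(1-\e)m$ such that:
\begin{itemize}
\item for $i\in\mathcal I$, we have $H(U^{[i+L]}\mid U^{[i]}=u)>(1-\e)L$ with probability more than $1-\e$ over $u$;
\item for $i\in\mathcal J$, we have $H(U'^{[i+L]}\mid U'^{[i]}=u)<\e L$ with probability more than $1-\e$ over $u$.
\end{itemize}
\end{thm}

Call $A\subset\Z$ \emph{$(d,C_0)$-sparse} if, for all integers $l,L\ge0$, the part of $A$ in any interval of length $2^{l+L}$ is covered by $C_02^{dL}$ intervals of length $2^l$. Translations and reflections preserve this property. Under the OSC the set $E_i$ is Ahlfors $d_i$-regular. Hence there is $C_0$ such that
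\begin{equation}\label{eq:sparse}
\{\lfloor ax+b\rfloor:x\in E_i\}\text{ is $(d_i,C_0)$-sparse for all }a,b\in\R.
\end{equation}

\begin{lem}\label{lem:porous}
Given $d\in[0,1]$, $C_0\ge1$ and $\beta>0$, there is $K\ge1$ such that the following holds for all large $m$. Let $U,U'$ be independent integer-valued random variables, each supported in an interval of length less than $2^m$. Suppose that, given any value of a random variable $V$, the variable $U$ lies in a $(d,C_0)$-sparse set. Then
\[
H(U\mid V)\le H(U)-(1-d)H(U')+\beta m+K\big(H(U+U')-H(U)\big).
\]
\end{lem}

\begin{proof}
Let $\e=\beta/7$ and choose $L\geq\e^{-1}\log(2C_0)$. Take $\delta\le 1$ from Theorem \ref{thm:Hoc}, and put $K=1/\delta$. The last term in the claimed inequality is non-negative. If $H(U+U')-H(U)\ge\delta m$, it is at least $m\ge H(U')$, and we are done.

Otherwise, translate $U$ and $U'$ so that Theorem \ref{thm:Hoc} applies. For $1\le i\le m$ set
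\[
u_i=\tfrac1LH(U^{[i+L]}\mid U^{[i]}),\qquad v_i=\tfrac1LH(U^{[i+L]}\mid U^{[i]},V),
\]
and define $u_i'$ from $U'$ in the same way as $u_i$. These numbers lie in $[0,1]$, and $v_i\le u_i$. By telescoping, $\sum u_i$, $\sum v_i$ and $\sum u_i'$ are at most $H(U)$, $H(U\mid V)$ and $H(U')$ respectively, and fall short of them by at most $L$.

Sparseness gives $v_i\le d+\e$ for all $i$. Also $u_i\ge1-2\e$ on $\mathcal I$ and $u_i'\le2\e$ on $\mathcal J$. Hence
\begin{align*}
H(U)-H(U\mid V)&\ge(1-d)\#\mathcal I-3\e m-L,\\
H(U')&\le\#\mathcal I+3\e m+L.
\end{align*}
The lemma follows once $2L\le\e m$.
\end{proof}

A \emph{direction} is a vector $\tau=(1,\tau_2,\dots,\tau_k)\in\R^k$. Projection along $\tau$ is the map
\[
P_\tau z=(z_2-\tau_2z_1,\dots,z_k-\tau_kz_1).
\]
A point $z\in\Z^k$ is determined by $z_1$ and $\lfloor P_\tau z\rfloor$. We call directions $\tau^1,\dots,\tau^k$ \emph{$\rho$-transverse} if $|\det(\tau^i_l)_{i,l=1}^j|\ge\rho$ for $j=1,\dots,k$.

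\begin{lem}\label{lem:group}
Given $C_0\ge1$ and $\beta\in(0,1)$, there is $R\in\N$ such that the following holds for all large $m$. Let $z$ be a random vector in $\Z^k$ with $|z|\le C_02^m$, whose $i$-th coordinate lies in a $(d_i,C_0)$-sparse set for each $i$. Let $\tau^1,\dots,\tau^k$ be $2^{-\beta m}$-transverse directions of norm at most $C_0$. Then for some $1\le r\le R$, the sum $Z$ of $r$ independent copies of $z$ satisfies
\begin{equation}\label{eq:group}
H(z)\le H(Z)-\sum_{i=1}^kw_i\,H\big(Z\mid\lfloor P_{\tau^i}Z\rfloor\big)+6k\beta m.
\end{equation}
\end{lem}

\begin{proof}
Let $K$ be as in Lemma \ref{lem:porous} for all of $d_1,\dots,d_k$. Put $t_0=\lceil2kK/\beta\rceil$ and $R=2^{t_0}$. For large $m$, a sum of at most $R$ copies of $z$ has entropy at most $2km$. Hence there is $r\in\{1,2,4,\dots,R/2\}$ such that
\[
\Delta:=H(Z+Z')-H(Z)\le\beta m/K,
\]
where $Z'$ is an independent copy of $Z$. Write $Z_{<i}$ and $Z_{\le i}$ for the initial segments of coordinates, and put $a_i=H(Z_i\mid Z_{<i})$. Then $\sum_i a_i=H(Z)$.

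We first show that
\begin{equation}\label{eq:g1}
H(z)\le\sum_id_ia_i+(2k+2)\beta m.
\end{equation}
Take $z$, $Z$ and $Z'$ independent. Since $I(z;z+Z)=H(z+Z)-H(Z)\le\Delta$, we have
\[
H(z)\le\Delta+H(Z\mid z+Z)=\Delta+\sum_iH(Z_i\mid Z_{<i},z+Z).
\]
Given $z+Z$, the coordinate $Z_i$ lies in a $(d_i,C_0)$-sparse set. Apply Lemma \ref{lem:porous}, with $2m$ in place of $m$, to $Z_i$ and $Z_i'$ conditioned on values of $Z_{<i}$ and $Z'_{<i}$. Averaging over these values gives
\[
H(Z_i\mid Z_{<i},z+Z)\le d_ia_i+2\beta m+K\big(H(Z_i+Z_i'\mid Z_{<i},Z'_{<i})-a_i\big).
\]
By the chain rule, $\sum_iH(Z_i+Z_i'\mid Z_{<i},Z'_{<i})\le H(Z+Z')$. Summing over $i$ proves \eqref{eq:g1}.

Next, with $A_i=H(Z\mid\lfloor P_{\tau^i}Z\rfloor)$, we show that
\begin{equation}\label{eq:g2}
A_1+\dots+A_j\le a_1+\dots+a_j+3k\beta m\qquad(1\le j\le k).
\end{equation}
Let $Z^1,\dots,Z^j$ be independent copies of $Z$. Put $V_i=\lfloor P_{\tau^i}Z^i\rfloor$ and $\Sigma=\sum_iZ^i_{\le j}$. Since $Z^i=Z^i_1\tau^i+(0,V_i)+O(1)$, the variables $\Sigma,V_1,\dots,V_j$ determine $\sum_iZ_1^i\tau^i_{\le j}$ up to $O(1)$. By transversality and Cramer's rule, they determine each $Z_1^i$ up to $O(2^{\beta m})$. Therefore
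\[
A_1+\dots+A_j=H(Z^1,\dots,Z^j\mid V_1,\dots,V_j)\le H(\Sigma)+k\beta m+O(1).
\]
On the other hand, $H(Z+Z')\ge H(Z_{\le j}+Z'_{\le j})+H(Z\mid Z_{\le j})$. Thus $H(Z_{\le j}+Z'_{\le j})-H(Z_{\le j})\le\Delta$, and \eqref{eq:KV} yields $H(\Sigma)\le a_1+\dots+a_j+k\Delta$. This proves \eqref{eq:g2}.

Since $1\ge w_1\ge\dots\ge w_k\ge0$, summation by parts in \eqref{eq:g2} gives $\sum w_iA_i\le\sum w_ia_i+3k\beta m$. Combining this with \eqref{eq:g1} and $\sum d_ia_i=H(Z)-\sum w_ia_i$, we obtain \eqref{eq:group}.
\end{proof}

\section{Slices in a spread-out family of directions}\label{S3}

For each $i$, fix a point $e_i\in E_i$ and a Borel choice of coding for the points of $E_i$. Let $x\in X$ and $t\ge1$. In the $i$-th coordinate, let $u$ be the shortest prefix of the coding of $x_i$ with $|\lambda_u|\le2^{-t}$, and set
\[
x_i^t=\phi_u(e_i),\qquad\lambda_i^t=\lambda_u.
\]
This defines vectors $x^t$ and $\lambda^t$ with $|x-x^t|=O(2^{-t})$. Because the ratios commute, $\lambda^t$ takes only polynomially many values in $t$. The contraction ratios will enter the proof only through this count.

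This section is devoted to the following estimate.

\begin{prop}\label{prop:slice}
Let $(x,\tau)$ be a random pair, where $x\in X$ and $\tau$ is a bounded direction. Suppose there are $C_1,\kappa>0$ such that
\begin{equation}\label{eq:spread}
\PP(|\xi\cdot\tau|\le\rho)\le C_1\rho^\kappa\quad\text{for all unit vectors $\xi$ and all }\rho>0.
\end{equation}
For $N=2^n$, put $\theta=2^{-N}\lfloor2^N\tau\rfloor$ and $Y=\lfloor2^{2N}P_\theta(x^{2N}-x^N)\rfloor$. Then, as $n\to\infty$,
\[
H(x^{2N}-x^N\mid Y,\theta)\le(\sigma+o(1))N.
\]
\end{prop}

No independence between $x$ and $\tau$ is assumed.

We first set up notation. Fix $\beta,\eta\in(0,1)$ and a power of two $M\ge1/\eta$. Let $T$ be the integer, depending on $\eta$ and $k$, that is specified in Lemma \ref{lem:level}. From now on $N$ is large. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$ and may depend on all these parameters. Constants written $C$ do not depend on $\beta,\eta,M,T$.

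For $0\le j\le T$, let $\cP_j$ be the partition of $[N,2N]$ into intervals of length $m_j=N/M^j$. Put
\[
\theta_j=2^{-m_j}\lfloor2^{m_j}\tau\rfloor,
\]
so that $\theta_j$ determines $\theta_{j+1}$. For $I=[a,b]\in\cP_j$, define
\[
x_I=x^b-x^a,\qquad Y_I=\lfloor2^bP_{\theta_j}x_I\rfloor,\qquad D_I=(x_{I'}:I'\in\cP_T,\ I'\subset I).
\]
We call $D_I$ the \emph{block} of $I$. It determines $x_I$, and $|x_I|\le C2^{-a}$. The variable $Y_I$ is a function of $(D_I,\theta_j)$.

\begin{lem}\label{lem:blocks}
Let $J=[a,b]\in\cP_j$.
\begin{enumerate}
\item[(i)] The $i$-th coordinate of $x_J$ lies in $\lambda_i^a(E_i-e_i)$.
\item[(ii)] $H(D_J\mid\lfloor2^bx_J\rfloor)=O(\log N)$.
\item[(iii)] Suppose $j<T$, and let $I_q=[a_q,b_q]$, $1\le q\le M$, be the intervals of $\cP_{j+1}$ in $J$, listed from left to right. Then
\begin{equation}\label{eq:carry}
2^{-b_q}Y_{I_q}=2^{-b}Y_J-\sum_{p<q}P_{\theta_j}x_{I_p}+O(2^{-b_q}).
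\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The $i$-th coordinate of $x_J$ equals $\lambda_i^a(\phi_v(e_i)-e_i)$, where $v$ is the shortest (possibly empty) continuation of the coding with $|\lambda_i^a\lambda_v|\le2^{-b}$. This gives (i).

By the OSC, an interval of length $2^{-b}/|\lambda_i^a|$ meets only boundedly many of the sets $\phi_v(E_i)$ with $v$ of this kind. So, given $\lambda^a$, the vector $x_J$ has $O(1)$ possible values in each cube of side $2^{-b}$. Now condition on $\lambda^t$ for all endpoints $t$ of $\cP_T$, at a cost of $O(\log N)$ in entropy. Let $I'=[a',b']\in\cP_T$ lie in $J$. Then $\lfloor 2^bx_J\rfloor$ and the earlier entries of $D_J$ determine $x_{I'}$ up to $O(2^{-b'})$, which leaves $O(1)$ possibilities. This proves (ii).

For (iii), note that $x_J=\sum_px_{I_p}$ and that the terms with $p>q$ are $O(2^{-b_q})$. Moreover $|\theta_j-\theta_{j+1}|\,|x_{I_q}|=O(2^{-m_{j+1}-a_q})=O(2^{-b_q})$.
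\end{proof}

Define
\[
h_j=\frac1N\sum_{J\in\cP_j}H(D_J\mid\theta_j),\qquad g_j=\frac1N\sum_{J\in\cP_j}H(D_J\mid Y_J,\theta_j).
\]
To prove Proposition \ref{prop:slice} it suffices to bound $g_0$. By Lemma \ref{lem:blocks}(ii), $0\le g_j\le h_j\le k+o(1)$. Subadditivity gives $h_j\le h_{j+1}$.

By \eqref{eq:carry}, the variables $\theta_j,Y_J,D_{I_1},\dots,D_{I_{q-1}}$ leave $O(1)$ possibilities for $Y_{I_q}$. The chain rule therefore gives $g_j\le g_{j+1}+o(1)$. Consequently the numbers
\[
\delta_j=(h_{j+1}-h_j)+|g_{j+1}-g_j|
\]
satisfy $\sum_{j<T}\delta_j\le3k$.

We next introduce a measure of how far the law of $Y_J$ is invariant under translations. A \emph{coupling} for $J\in\cP_j$ is a joint law of $(\theta_j,Y,Y')$ such that both $(\theta_j,Y)$ and $(\theta_j,Y')$ are distributed as $(\theta_j,Y_J)$. Its \emph{size} $v$ and \emph{cost} $c$ are
\begin{align*}
v&=H(Y'\mid Y,\theta_j)=H(Y\mid Y',\theta_j),\\
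c&=I(Y;Y'-Y\mid\theta_j)=H(Y'-Y\mid\theta_j)-v.
\end{align*}
Reversing a coupling, that is, exchanging $Y$ and $Y'$, changes neither.

Two couplings can be composed by forming a Markov chain $Y\to Y'\to Y''$ conditionally on $\theta_j$. The cost of $(Y,Y'')$ is at most the sum of the two costs. Indeed, with $V=Y'-Y$ and $V'=Y''-Y'$, and conditionally on $\theta_j$,
\[
I(Y;V+V')\le I(Y;V)+I(Y,V;V')=I(Y;V)+I(Y';V').
\]

A \emph{family at level $j$} consists of one coupling for each $J\in\cP_j$. Its size and cost are $\frac1N\sum_Jv_J$ and $\frac1N\sum_Jc_J$. Let $S_j(\e)$ be the largest size of a family at level $j$ with cost at most $\e$. The maximum exists by compactness, and $0\le S_j(\e)\le k$.

A family at level $j$ gives rise to a \emph{derived family} at level $j+1$, as follows. Realize the coupling for $J$ as $(Y_J,L_J)$, where $L_J$ is conditionally independent of everything else given $(\theta_j,Y_J)$. Given $\theta_j$ and $L_J=y$, draw $D_J'$ from the law of $D_J$ given $\theta_j$ and $Y_J=y$, independently of everything else. Then $(\theta_j,D_J')$ is distributed as $(\theta_j,D_J)$. For $I\in\cP_{j+1}$ with $I\subset J$, compute $Y_I'$ from $(D'_I,\theta_{j+1})$ in the same way as $Y_I$ is computed from $(D_I,\theta_{j+1})$. The derived coupling for $I$ is the law of $(\theta_{j+1},Y_I,Y_I')$.

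\begin{lem}\label{lem:descent}
If a family at level $j$ has size $v$ and cost $c$, then its derived family has size at least $v-\delta_j$ and cost at most $c+\delta_j+o(1)$.
\end{lem}

\begin{proof}
Fix $J$, and abbreviate the subscript $I_q$ to $q$. By construction,
\begin{equation}\label{eq:givenL}
H(D_J\mid L_J,\theta_j)=v_J+H(D_J\mid Y_J,\theta_j).
\end{equation}
The left-hand side is unchanged if we also condition on $D_J'$. It is therefore at most
\[
\sum_qH(D_q\mid Y_q',\theta_{j+1})\le\sum_q\big(v_q+H(D_q\mid Y_q,\theta_{j+1})\big).
\]
Summing over $J$ gives the bound on the size.

For the cost, put $V=L_J-Y_J$. We have
\begin{align*}
H(D_J,D_J'\mid V,\theta_j)&=H(Y_J\mid V,\theta_j)+2H(D_J\mid Y_J,\theta_j)\\
&=H(D_J\mid\theta_j)+H(D_J\mid Y_J,\theta_j)-c_J.
\end{align*}
Let $G_q=(\theta_j,V,(D_p,D_p')_{p<q})$. Applying \eqref{eq:carry} to both $D_J$ and $D_J'$, we see that $G_q$ leaves $O(1)$ possibilities for $Y_q'-Y_q$. This has two consequences:
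\begin{align*}
c_q&\le H(Y_q\mid\theta_{j+1})-H(Y_q\mid G_q)+O(1),\\
H(D_q,D_q'\mid G_q)&\le H(Y_q\mid G_q)+2H(D_q\mid Y_q,\theta_{j+1})+O(1).
\end{align*}
Add these inequalities, sum over $q$, and use the chain rule. We get
\begin{align*}
\sum_qc_q\le c_J&+\sum_qH(D_q\mid\theta_{j+1})-H(D_J\mid\theta_j)\\
&+\sum_qH(D_q\mid Y_q,\theta_{j+1})-H(D_J\mid Y_J,\theta_j)+O(1).
\end{align*}
Summing over $J$ completes the proof.
\end{proof}

We can now choose a level at which all these quantities are stable.

\begin{lem}\label{lem:level}
There are $T\in\N$ and $\e_0>0$, depending only on $\eta$ and $k$, with the following property. For every large $N$ there are $j<T$ and $\e\in[\e_0,\eta]$ such that
\[
\delta_j\le\e/2\qquad\text{and}\qquad S_{j+1}(5\e)\le S_j(\e)+\eta.
\]
\end{lem}

\begin{proof}
Put $T_1=\lceil k/\eta\rceil$, $\e_t=5^{t-T_1}\eta$ and $T=T_1\lceil6k/\e_0\rceil$. Since $\sum\delta_j\le3k$, there are $T_1$ consecutive indices $j_0,\dots,j_0+T_1-1$ on which $\delta_j\le\e_0/2$. The differences $S_{j_0+t+1}(\e_{t+1})-S_{j_0+t}(\e_t)$, for $0\le t<T_1$, have sum at most $k$. One of them is therefore at most $\eta$.
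\end{proof}

Fix such $j$ and $\e$, and write $m=m_j$ and $S=S_j(\e)$. By Lemma \ref{lem:descent},
\begin{equation}\label{eq:double}
S_j(2\e)\le S_{j+1}(3\e)+\delta_j\le S+2\eta.
\end{equation}
Fix a family at level $j$ of size $S$ and cost at most $\e$, realized as above. Put $\Lambda_J=(\theta_j,L_J)$. We think of $\Lambda_J$ as naming a direction together with an approximate coset that contains the projection of the block.

Let $\Lambda_J^1,\dots,\Lambda_J^k$ be drawn from the conditional law of $\Lambda_J$ given $(D_J,\theta_{j+1})$, independently of each other and of everything else. Let $\theta^i$ be the direction recorded in $\Lambda^i_J$. Below, a bar over $H$ or $I$ means that we sum over $J\in\cP_j$ and divide by $N$.

By \eqref{eq:givenL}, $\bar H(D_J\mid\Lambda_J)=g_j+S$. The key point is that conditioning on all $k$ copies loses almost nothing more.

\begin{lem}\label{lem:labels}
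We have $\bar H(D_J\mid\Lambda_J^1,\dots,\Lambda_J^k)\ge g_j+S-2k\eta$.
\end{lem}

\begin{proof}
Let $v$ be the size of the derived family. By Lemma \ref{lem:descent}, $v\ge S-\eta$, and the cost of this family is at most $2\e$.

For each $I\in\cP_{j+1}$, draw $\ell_I$ from the conditional law of $Y_I'$ given $(\theta_{j+1},Y_I)$, independently for different $I$ and independently of everything else. Put $\ell_J=(\theta_{j+1},(\ell_I)_{I\subset J})$. We shall show that $\ell_J$ and $\Lambda_J$ carry nearly the same information about $D_J$. First, by subadditivity,
\begin{equation}\label{eq:l1}
\bar H(D_J\mid\ell_J)\le g_{j+1}+v.
\end{equation}

Given $\theta_{j+1}$, the sequence $Y_I'\to Y_I\to\ell_I$ is a Markov chain. So the pairs $(Y_I',\ell_I)$ form a family at level $j+1$ of cost at most $4\e$. By Lemma \ref{lem:level}, its size is at most $S+\eta$. Since $D_J'$ is independent of $\ell_I$ given $\Lambda_J$,
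\[
H(\ell_I\mid\Lambda_J)=H(\ell_I\mid\Lambda_J,D_J')\le H(\ell_I\mid Y_I',\theta_{j+1}).
\]
Hence
\[
I(D_J;\ell_J\mid\Lambda_J)\le\sum_{I\subset J}\big(H(\ell_I\mid Y_I',\theta_{j+1})-H(\ell_I\mid Y_I,\theta_{j+1})\big),
\]
and so $\bar I(D_J;\ell_J\mid\Lambda_J)\le S+\eta-v$. It follows that
\begin{equation}\label{eq:l2}
\bar H(D_J\mid\ell_J,\Lambda_J)\ge g_j+v-\eta\ge g_j+S-2\eta.
\end{equation}
Comparing \eqref{eq:l1} with the first inequality in \eqref{eq:l2}, we obtain
\[
\bar I(D_J;\Lambda_J\mid\ell_J)\le\delta_j+\eta\le2\eta.
\]

Each triple $(D_J,\ell_J,\Lambda_J^i)$ is distributed as $(D_J,\ell_J,\Lambda_J)$, and the $\Lambda_J^i$ are conditionally independent given $(D_J,\ell_J)$. By \eqref{eq:sub},
\begin{align*}
\bar H(D_J\mid\ell_J,\Lambda_J^1,\dots,\Lambda_J^k)&\ge\bar H(D_J\mid\ell_J)-k\,\bar I(D_J;\Lambda_J\mid\ell_J)\\
&=\bar H(D_J\mid\ell_J,\Lambda_J)-(k-1)\bar I(D_J;\Lambda_J\mid\ell_J)\\
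&\ge g_j+S-2k\eta.
\end{align*}
Removing $\ell_J$ from the conditioning can only increase the entropy.
\end{proof}

The hypothesis \eqref{eq:spread} is used only in the next lemma.

\begin{lem}\label{lem:transverse}
On average over $J\in\cP_j$, the probability that $\theta^1,\dots,\theta^k$ fail to be $2^{-\beta m}$-transverse is at most $C\eta/\beta$.
\end{lem}

\begin{proof}
For $i\ge2$, data processing bounds $I(\theta^i;\theta^1,\dots,\theta^{i-1})$ by
\[
I(\theta_j;D_J,\theta_{j+1})\le H(\theta_{j+1})+\sum_{I\subset J}H(D_I\mid\theta_{j+1})-H(D_J\mid\theta_j).
\]
The average of the right-hand side over $J$ is at most $(k/M+\delta_j+o(1))m\le(k+1)\eta m$.

Let $\Delta_i=\det(\theta^p_l)_{p,l=1}^i$, so that $\Delta_1=1$, and put $\rho=2^{-\beta m/k}$. Expanding along the last row gives $\Delta_i=\xi\cdot\theta^i$, where $\xi$ depends only on $\theta^1,\dots,\theta^{i-1}$ and $|\xi|\ge|\Delta_{i-1}|$. Recall that $|\theta_j-\tau|\le C2^{-m}\le C\rho$. So if $\theta^i$ were independent of $(\theta^1,\dots,\theta^{i-1})$, then by \eqref{eq:spread} the event $|\Delta_i|<\rho|\Delta_{i-1}|$ would have probability at most $C\rho^\kappa$.

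By \eqref{eq:event}, its true probability is at most $C\eta/\beta$ on average over $J$. Outside these $k-1$ events, every $|\Delta_i|$ is at least $\rho^k=2^{-\beta m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slice}]
For $J=[a,b]\in\cP_j$, put
\[
z_J=\lfloor2^bx_J\rfloor,\qquad\cK_J=(\Lambda_J^1,\dots,\Lambda_J^k,\lambda^a).
\]
By Lemmas \ref{lem:blocks}(ii) and \ref{lem:labels},
\begin{equation}\label{eq:lower}
\bar H(z_J\mid\cK_J)\ge g_j+S-2k\eta-o(1).
\end{equation}

Condition on a value of $\cK_J$. By Lemma \ref{lem:blocks}(i) and \eqref{eq:sparse}, $z_J$ satisfies the hypotheses of Lemma \ref{lem:group} with a constant $C_0$ independent of $\beta$ and $\eta$. In particular, the integer $R$ of that lemma does not depend on $\eta$.

If $\theta^1,\dots,\theta^k$ are $2^{-\beta m}$-transverse, let $Z_J$ be the sum of $r\le R$ conditionally independent copies of $z_J$ given by Lemma \ref{lem:group}. Otherwise take $r=1$; then \eqref{eq:group} holds trivially with error term $2km$. Write
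\[
V^i_J=\lfloor P_{\theta^i}Z_J\rfloor,\qquad A_i=\bar H(Z_J\mid V_J^i,\cK_J).
\]
Since $V_J^i$ and the first coordinate of $Z_J$ determine $Z_J$, we have $0\le A_i\le1+o(1)$. Averaging \eqref{eq:group} and using Lemma \ref{lem:transverse}, we get
\begin{equation}\label{eq:upper}
\bar H(z_J\mid\cK_J)\le\bar H(Z_J\mid\cK_J)-\sum_iw_iA_i+6k\beta+C\eta/\beta.
\end{equation}

We claim that, for each $i$,
\begin{equation}\label{eq:proj}
\bar H(V_J^i\mid\cK_J)\le S+4R\eta+o(1).
\end{equation}
Let $Y^i=\lfloor2^bP_{\theta^i}x_J\rfloor$, so that $(\Lambda_J^i,Y^i)$ is distributed as $(\Lambda_J,Y_J)$. We may construct $Z_J$ from conditionally independent copies of $x_J$. Then $V_J^i=Y_1+\dots+Y_r+O(1)$, where the $Y_l$ are the corresponding copies of $Y^i$.

Draw $U$ from the law of $Y^i$ given $\Lambda_J^i$, independently of everything else. For each value of $\cK_J$, inequality \eqref{eq:KV} gives
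\[
H(Y_1+\dots+Y_r)\le H(U-Y_1-\dots-Y_r)\le H(U)+R\big(H(U-Y_1)-H(U)\big).
\]
Now $\bar H(U\mid\cK_J)=S$ and $\bar H(U-Y_1\mid\cK_J)\le\bar H(U-Y^i\mid\theta^i)$. The law of $(\theta^i,Y^i,U)$ is the composition of the chosen coupling for $J$ with its reversal. These compositions form a family of cost at most $2\e$, and $\bar H(U-Y^i\mid\theta^i)$ is its size plus its cost. By \eqref{eq:double}, this is at most $S_j(2\e)+2\e\le S+4\eta$. The claim follows.

Let $A=\min_iA_i$. Since $\bar H(Z_J\mid\cK_J)=\bar H(V_J^i\mid\cK_J)+A_i$ for each $i$, \eqref{eq:proj} gives
\[
\bar H(Z_J\mid\cK_J)\le S+4R\eta+A+o(1).
\]
Substitute this into \eqref{eq:upper} and compare with \eqref{eq:lower}. The terms $S$ cancel, leaving
\begin{align*}
g_j&\le A\Big(1-\sum_iw_i\Big)+6k\beta+C(R+1/\beta)\eta+o(1)\\
&\le\sigma+6k\beta+C(R+1/\beta)\eta+o(1).
\end{align*}
Finally, $\frac1NH(x^{2N}-x^N\mid Y,\theta)\le g_0\le g_j+o(1)$. Let $N\to\infty$, then $\eta\to0$, and then $\beta\to0$.
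\end{proof}

\section{Proofs of Theorems \ref{thm:two} and \ref{thm:main} and Corollary \ref{cor:single}}\label{S4}

We start with the main theorem. Curvature will supply \eqref{eq:spread}, while the $C^2$ bound makes the curve straight between the scales $2^{-N}$ and $2^{-2N}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\Gamma=(f_1,\dots,f_k)$. Suppose that the set in the theorem has dimension greater than some $\alpha>\sigma$. Where $W\ne0$, one of $f_1',\dots,f_1^{(k)}$ is non-zero, so by Rolle's theorem the zeros of $f_1'$ there are isolated. By countable stability there is a compact interval $I_0$ on which $W$ and $f_1'$ do not vanish, and such that $\dH(I_0\cap\Gamma^{-1}(X))>\alpha$.

By Frostman's lemma there is a random $t\in I_0\cap\Gamma^{-1}(X)$ that lies in any given interval of length $\rho$ with probability $O(\rho^\alpha)$. Set
\[
x=\Gamma(t),\qquad\tau=\Gamma'(t)/f_1'(t).
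\]

We first verify \eqref{eq:spread}. For a unit vector $\xi$, put $g=\xi\cdot\Gamma'$. Since $W\neq0$ on $I_0$, there is $c>0$ such that $\max_{0\le l<k}|g^{(l)}|\ge2c$ on $I_0$ for every $\xi$. By uniform continuity we can cut $I_0$ into finitely many intervals, independent of $\xi$, on each of which $|g^{(l)}|\ge c$ for some $l<k$.

Consider one of these intervals, and let $\rho<\min\{c,1\}$. If $l=0$, the set $\{|g|\le\rho\}$ is empty there. If $l\ge1$, Rolle's theorem shows that it has at most $2k$ components. By the mean value theorem for $l$-th differences, each component has length $O(\rho^{1/l})$. Thus \eqref{eq:spread} holds with $\kappa=\alpha/(k-1)$.

The value of $x^N$ confines $t$ to an interval of length $O(2^{-N})$, so $H(x^N)\ge\alpha N-O(1)$. Fix $\alpha'\in(\sigma,\alpha)$. Then for infinitely many $N=2^n$,
\begin{equation}\label{eq:incr}
H(x^{2N}\mid x^N)\ge H(x^{2N})-H(x^N)\ge\alpha'N,
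\end{equation}
since otherwise summation would give $H(x^{2^n})\le\alpha'2^n+O(1)$.

Let $\theta$ and $Y$ be as in Proposition \ref{prop:slice}. Given the value of $x^N$, fix a parameter $t_0$ compatible with it. Then $|t-t_0|=O(2^{-N})$, so $\theta$ is within $O(2^{-N})$ of $\Gamma'(t_0)/f_1'(t_0)$ and has $O(1)$ possible values. By Taylor's theorem,
\[
x^{2N}=\Gamma(t_0)+(t-t_0)f_1'(t_0)\theta+O(2^{-2N}).
\]
Since $P_\theta\theta=0$, we obtain
\[
P_\theta(x^{2N}-x^N)=P_\theta(\Gamma(t_0)-x^N)+O(2^{-2N}).
\]
Hence $H(Y,\theta\mid x^N)=O(1)$. Together with \eqref{eq:incr}, this gives
\[
H(x^{2N}-x^N\mid Y,\theta)\ge H(x^{2N}\mid x^N)-O(1)\ge\alpha'N-O(1)
\]
for infinitely many $N=2^n$, contradicting Proposition \ref{prop:slice}.

In the analytic case, $f_1',\dots,f_k'$ are linearly independent. Their Wronskian $W$ is then not identically zero, so it has only countably many zeros.
\end{proof}

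\begin{proof}[Proof of Theorem \ref{thm:two}]
Apply Theorem \ref{thm:main} with $k=2$, $f_1(t)=t$ and $f_2=f$, for which $W=f''$. For the last assertion, note that $f(E)\cap F$ is a Lipschitz image of $E\cap f^{-1}(F)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:single}]
Part (i) is Theorem \ref{thm:two} with $F=E$. Part (ii) is Theorem \ref{thm:main} with $E_i=E$ and $f_i(t)=t^i$.
\end{proof}

\section{No dimension drop for $C^1$-intersections: proof of Theorem \ref{thm:C1}}\label{S5}

The idea is to insert, at sparse places in the coding, words that steer the local slope towards $\gamma$.

\begin{proof}[Proof of Theorem \ref{thm:C1}]
Let $d=\dH E$, let $\Pi$ be the coding map, and write $E_u=\phi_u(E)$. By the SSC, two points whose codings have longest common prefix $u$ are at distance comparable to $|\lambda_u|$. Fix a small $\e>0$. In this proof, $C$ depends only on the IFS and $\gamma$.

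As $a$ and $b$ range over concatenations of the words $11$ and $22$, the quotients $\lambda_b/\lambda_a$ are dense in $(0,\infty)$. We can therefore choose words $a_n,b_n$ inductively so that
\[
\gamma_n:=\prod_{i\le n}\lambda_{b_i}/\lambda_{a_i}\quad\text{satisfies}\quad|\gamma_n-\gamma|\le\e/n.
\]
Adding a long common prefix to $a_n$ and $b_n$ does not change $\gamma_n$. So we may also assume that $E_{a_n}\cup E_{b_n}$ has diameter at most $\e/n$. Choose integers $N_n\ge n(|a_1|+\dots+|a_{n+1}|)$, where $|a|$ denotes the length of $a$.

For a sequence $\omega=(\omega_n)$ of words with $|\omega_n|=N_n$, set
\[
x(\omega)=\Pi(a_1\omega_1a_2\omega_2\cdots),\qquad y(\omega)=\Pi(b_1\omega_1b_2\omega_2\cdots).
\]
Let $A\subset E$ be the compact set of all points $x(\omega)$. Choose the letters of the $\omega_n$ independently with probabilities $|\lambda_i|^d$. The words $a_n$ occupy a vanishing proportion of any long prefix, so the resulting measure on $A$ gives each $E_u$ mass at most $|\lambda_u|^{d-o(1)}$. Hence $\dH A=d$.

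Define $h$ on $A$ by $h(x(\omega))=y(\omega)-\gamma x(\omega)$. Suppose that $\omega$ and $\omega'$ first differ in the $n$-th word. Let $u$ and $\tilde u$ be the longest common prefixes of their $x$-codings and their $y$-codings, so that $\lambda_{\tilde u}=\gamma_n\lambda_u$. Write
\[
x(\omega)=\phi_u(p),\quad y(\omega)=\phi_{\tilde u}(q),\quad x(\omega')=\phi_u(p'),\quad y(\omega')=\phi_{\tilde u}(q').
\]
The codings of $p$ and $q$ begin with the remainder of $\omega_n$, followed by $a_{n+1}$ and $b_{n+1}$ respectively. Thus $|p-q|\le\e/n$, and likewise $|p'-q'|\le\e/n$. It follows that
\[
|h(x(\omega))-h(x(\omega'))|=|\lambda_u|\,|\gamma_n(q-q')-\gamma(p-p')|\le\frac{C\e}{n}\,|x(\omega)-x(\omega')|.
\]
So there is a non-decreasing function $\psi\le C\e$ with $\psi(0+)=0$ such that, on $A$,
\begin{equation}\label{eq:flat}
|h(x)-h(x')|\le\psi(|x-x'|)\,|x-x'|.
\end{equation}

We extend $h$ first to $E$ and then to $\R$. For $x\in E\setminus A$, let $u$ be the longest prefix of its coding such that $E_u$ meets $A$. Let $\pi(x)$ be a point of $A\cap E_u$ depending only on $u$. For $x\in A$, put $\pi(x)=x$. If two points have longest common prefix $v$, then their images under $\pi$ either coincide or both lie in $E_v$. So $\pi$ is $C$-Lipschitz, and $h\circ\pi$ extends $h$ to $E$. It satisfies \eqref{eq:flat} with another function $\psi$ of the same kind.

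On each bounded gap $(p,q)$ of $E$, put
\[
h(x)=h(p)+(h(q)-h(p))(3s^2-2s^3),\qquad s=\frac{x-p}{q-p}.
\]
On the two unbounded gaps, extend $h$ by constants. On a gap $(p,q)$, the derivative is at most $\frac32\psi(q-p)$ in absolute value and tends to zero at the endpoints. Together with \eqref{eq:flat}, this shows that $h\in C^1(\R)$, that $h'=0$ on $E$, and that $|h'|\le C\e$.

For small $\e$, the map $f(x)=\gamma x+h(x)$ is thus a $C^1$-diffeomorphism with $f'=\gamma$ on $E$. Since $f(x(\omega))=y(\omega)\in E$, the intersection $f(E)\cap E$ contains $f(A)$, which has dimension $d$.
\end{proof}

\end{document}
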